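# Nonuniformizable skew cylinders in the plane: explicit, stable and typical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glutsyuk showed that simultaneous uniformization of leaves fails on certain specially constructed algebraic surfaces, and asked whether it can fail on $\mathbb C^2$ or $\mathbb P^2$. We give an explicit polynomial on $\mathbb C^2$ for which it fails, and extend his theorem to every smooth affine or projective surface. We then disprove the conjecture for generic foliations of $\mathbb C^2$ and $\mathbb P^2$: in every degree $n\ge2$ there is a nonempty open set of foliations with no simultaneous uniformization over any cross-section. A Kostlan random vector field of large degree $n$ on $\mathbb C^2$ has this property with probability at least $1-e^{-cn^2}$.

## 1. Introduction

Let $\mathcal F$ be a holomorphic foliation by curves, with isolated singularities, on a complex surface $X$. Leaves do not contain singular points. A *cross-section* is a holomorphically embedded disc $\Delta$ transverse to $\mathcal F$.

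The *skew cylinder* $U_\Delta=U_\Delta(\mathcal F)$ is the set of leafwise paths starting on $\Delta$, up to leafwise homotopy with fixed ends. The end point of a path gives complex charts on $U_\Delta$. The starting point gives a submersion $U_\Delta\to\Delta$, whose fibres are the universal covers of the leaves. The cylinder is Hausdorff when $X$ is Stein [I1] and for generic foliations of $\mathbb P^2$ [Br], although our proofs do not use this.

A *uniformization* of $U_\Delta$ is a holomorphic map $f:U_\Delta\to\mathbb P^1$ that is injective on every fibre. Equivalently, it is a fibre-preserving biholomorphism onto a domain in $\Delta\times\mathbb P^1$. We call $\mathcal F$ **nowhere uniformizable** if no cross-section, however small, has a uniformizable cylinder.

### Previous results

Ilyashenko conjectured that Stein skew cylinders are uniformizable, in analogy with Bers' theorem for families of compact curves (see [IS]). Uniformizability, with additional regularity, implies persistence of complex limit cycles [I3]. The best negative results known to me are the following.

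* Glutsyuk [G1, Theorem 1] constructed a smooth algebraic surface in $\mathbb C^5$ (or $\mathbb P^5$) and a polynomial on it whose level curves give a nonuniformizable cylinder. His Question 1 asks whether the surface can be $\mathbb C^2$ or $\mathbb P^2$, and whether there is any polynomial or entire vector field on $\mathbb C^2$, or foliation of $\mathbb P^2$, with such a cylinder.
* In [G2] he constructed a nowhere uniformizable foliation, again on a specially chosen affine surface.
* Deroin and Guillot [DG] proved that a foliation of $\mathbb P^2$ of degree at least two with nondegenerate singularities has no strongly uniformizable foliated projective structure. As they point out, having such a structure is a stronger condition than simultaneous uniformization, so their theorem does not exclude the latter.

Shcherbakov [Sh, Introduction] records the conjecture as open for generic foliations of $\mathbb C^2$ and $\mathbb P^2$.

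### New results

Define
$$
E(x)=\Bigg(\sum_{j=0}^4\binom{1/100}{j}(x-1)^j\Bigg)^{100},\qquad
P(x,y)=xy+y(1-xy)^2\big(E(x)-x\big).
$$
Note that $P(1,t)=t$.

**Theorem A.**

1. *For the foliation of $\mathbb C^2$ or $\mathbb P^2$ by level curves of $P$, the cylinder over $\Delta_r=\{(1,t):|t|<r\}$ is not uniformizable when $r$ is large.*
2. *On every smooth affine (respectively projective) surface $X$ there are a regular (respectively rational) function $Q$ and a holomorphic map $i$ from the unit disc to $X$, with $Q\circ i=\mathrm{id}$, such that the foliation $Q=\mathrm{const}$ has a nonuniformizable cylinder over the image of $i$.*

**Theorem B.**

1. *The quadratic vector field*
$$v_0=(x^2-1)\,\partial_x+\Big(y^2+\frac{x^2-1}4\Big)\partial_y$$
*has a nonuniformizable cylinder over a disc in a horizontal line.*
2. *For every $n\ge2$, the nowhere uniformizable foliations contain a nonempty open subset of the space of polynomial vector fields of degree $n$ on $\mathbb C^2$. They also contain a nonempty open subset of the space of degree $n$ foliations of $\mathbb P^2$.*

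The bound $n\ge2$ is sharp. Vector fields of degree at most one on $\mathbb C^2$, and foliations of degree one on $\mathbb P^2$, are given by complete flows, and complex time uniformizes all their cylinders. For a foliation of degree zero the cylinders are line bundles over a disc.

A *Kostlan form* of degree $n$ on $\mathbb C^3$ is $\sum_{|\alpha|=n}\xi_\alpha\sqrt{n!/\alpha!}\,Z^\alpha$, where the $\xi_\alpha$ are independent standard complex Gaussians. Let $Q_0,Q_1,Q_2$ be independent Kostlan forms of degree $n$.

**Theorem C.**

1. *There is $c>0$ such that, for large $n$, the field $Q_1(1,x,y)\partial_x+Q_2(1,x,y)\partial_y$ is nowhere uniformizable outside an event of probability at most $e^{-cn^2}$.*
2. *For every nonempty open $O\subset\mathbb P^2$ there is $c>0$ such that the following holds for large $n$, outside an event of probability at most $e^{-cn^2}$. For the foliation of $\mathbb P^2$ induced by $\sum Q_j\partial_{Z_j}$, some point of $O$ lies on no cross-section with a uniformizable cylinder.*

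Theorem A answers Question 1 of [G1]. Theorem B disproves the generic conjecture in every degree $n\geq 2$, whether "generic" means dense, residual or of full measure. I do not prove that nowhere uniformizable foliations are dense in a fixed degree.

### Tools and credit

Write $\{f,z\}$ for the Schwarzian derivative. We use the chain rule
$$\{f,z\}=\{f,\zeta\}(d\zeta/dz)^2+\{\zeta,z\}$$
and the Kraus–Nehari inequality [Ne]: if $f$ is meromorphic and injective for $|z-z_0|<r$, then
$$|\{f,z\}(z_0)|\le 6/r^2. \tag{1}$$
In particular, an injective meromorphic function on $\mathbb C$ has zero Schwarzian. We also use the following theorem.

**Density theorem** (Khudai-Verenov, Ilyashenko [KV, I2]; see [IY, §28]). *Let $n\ge2$. Almost every polynomial vector field of degree $n$ defines a degree $n$ foliation of $\mathbb P^2$ with these properties. The line at infinity $L_\infty$, minus its singular points, is a leaf. The multipliers of its holonomy form a dense subgroup of $\mathbb C^*$. Every other leaf is dense.*

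Testing the Schwarzian on parabolic leaves is an idea of [G1], and the use of an attracting cycle and dense leaves follows [G2]. Section 3 adapts Ilyashenko's maximum principle and normal family arguments [I1, IS]. Section 5 uses a covering argument of blender type [BD]; compare the stable density of leaves in [LR]. Section 6 follows the barrier and concentration method of Nazarov and Sodin [NS].

## 2. The explicit polynomial

We prove Theorem A(1). The line at infinity is the polar set of $P$, so it is invariant, and it suffices to work in $\mathbb C^2$.

The sum defining $E$ is the Taylor polynomial of $x^{1/100}$ at $1$. Hence $E(x)-x=O((x-1)^5)$. Since $|\binom{1/100}{j}|\le\frac1{100j}$ for $j\ge1$, for $|x-1|\le4$ this sum differs from $1$ by at most
$$\tfrac1{100}\big(4+8+\tfrac{64}3+64\big)<1 .$$
So $E$ has no zero in that disc.

Suppose that $f$ uniformizes $U_{\Delta_r}$. Near the base points, $t=P$ and $x$ are coordinates on the cylinder. Let $S(t)$ be the fibrewise Schwarzian $\{f,x\}$ at the base point $(1,t)$. It is holomorphic for $|t|<r$.

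*The leaf $t=0$.* We have $P(x,0)=0$ and $P_y(x,0)=E(x)$. So this leaf contains the disc $\{|x-1|<4,\ y=0\}$, and (1) gives $|S(0)|\le3/8$.

*The leaf $t=1$.* Along the hyperbola $xy=1$ we have $P=1$ and $dP=d(xy)\ne0$. The hyperbola is therefore a leaf, and its universal cover is $\mathbb C$ with coordinate $\log x$. Hence
$$S(1)=\{\log x,x\}\big|_{x=1}=1/2 .$$

*Growth of $S$.* In the coordinates $x$ and $\eta=xy$,
$$P=\eta+\eta(1-\eta)^2H(x),\qquad H(x)=\frac{E(x)-x}{x},$$
and $|H(x)|\le C|x-1|^5$ for $|x-1|\le\frac12$. Fix $0<c\le\frac12$ with $8Cc^5\le1$, and put $M=1+|t|$.

If $|\eta-t|=M$ and $|x-1|<cM^{-2/5}$, then
$$|\eta(1-\eta)^2H(x)|\le 8CM^3|x-1|^5<M .$$
By Rouché's theorem, the equation $P=t$ has exactly one root $\eta(x)$ with $|\eta-t|<M$. This root is simple, and $\eta(1)=t$. So the leaf through $(1,t)$ contains a graph over $|x-1|<cM^{-2/5}$. By (1),
$$|S(t)|\le6c^{-2}(1+|t|)^{4/5}.$$

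The Schwarz lemma now gives
$$\frac18\le|S(1)-S(0)|\le\frac{12c^{-2}(1+r)^{4/5}}{r},$$
which is false for large $r$. ∎

## 3. Nonuniformizability is stable

Let $B_R\subset\mathbb C^2$ be the open ball of radius $R$ about $0$, and let $\|\cdot\|_R$ be the supremum norm on it. For a vector field $v$, the *time form* $dz$ on its leaves is defined by $dz(v)=1$. The *time length* of a leafwise path is $\int|dz|$. A path is *polygonal* if it is piecewise linear in $z$.

To transplant an example into another foliation, we must prevent its leafwise loops from becoming contractible there.

**Definition.** An *$R$-window* of $(X,\mathcal F)$ is a holomorphic embedding $\varphi:B_R\to X$, together with a holomorphic vector field $v$ on $B_R$ that has isolated zeros and defines $\varphi^*\mathcal F$, such that:

> **(W)** If $J$ is a closed Jordan domain in the universal cover of a leaf, and $\partial J$ projects to a polygonal path in $\varphi(B_R)$ of time length at most $R$, then $J$ projects into $\varphi(B_R)$.

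Recall that a degree $n$ foliation of $\mathbb P^2$ is given in any affine chart $u=(x,y)$ by a field
$$v(u)=a(u)+g(u)\,u,\qquad \deg a\le n,\quad g\text{ homogeneous of degree }n\text{ or zero}. \tag{2}$$
Near a point at infinity where $w=1/x$ is a local equation of $L_\infty$, the field $w^{n-1}v$ is holomorphic and vanishes only at singular points.

**Lemma 1.** *Condition (W) holds in each of the following cases.*

1. *$X$ is a closed submanifold of $\mathbb C^N$, and $\varphi(B_R)$ is the intersection of $X$ with a convex set.*
2. *$\mathcal F$ is a degree $n$ foliation of $\mathbb P^2$, $\varphi$ is the restriction of an affine chart, $v$ is as in (2), $R\ge1$, and $\|v-v'\|_R<1/R$ for some polynomial field $v'$ of degree at most $n$.*

*Proof.* Case 1 follows from the maximum principle.

In case 2, $g(u)u$ is the homogeneous part of degree $n+1$ of $v-v'$. Cauchy's estimate gives $|g(u)||u|\le1/R$ on $B_R$, and hence $\|g\|_R\le R^{-2}$. Along a leaf,
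$$g\,dz=\frac{dx}{x}-\frac{a_1}{x}\,dz ,$$
where $a_1$ is the first component of $a$.

Suppose the leaf meets $L_\infty$ at a point where $w=1/x$ is a local equation of $L_\infty$; the case of $1/y$ is symmetric. There $dz$ is $w^{n-1}$ times a holomorphic form, so $a_1\,dz/x$ is holomorphic. Thus $g\,dz$ has a simple pole whose residue is a negative integer. These are its only poles. But
$$\Big|\int_{\partial J}g\,dz\Big|\le R\cdot R^{-2}<2\pi .$$
So $J$ projects into $\mathbb C^2$, and then into $B_R$ by the maximum principle. ∎

**Lemma 2 (stability).** *Let $v$ be a polynomial vector field on $\mathbb C^2$ with isolated zeros. Let $\Delta$ be a cross-section, relatively compact in a larger one, such that $U_\Delta(v)$ is not uniformizable. Then the following holds for all large $R$. If a foliation $\mathcal F$ has an $R$-window $(\varphi,v')$ with $\|v'-v\|_R<1/R$, then $\varphi(\Delta)$ is a cross-section and $U_{\varphi(\Delta)}(\mathcal F)$ is not uniformizable.*

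*Proof.* Transversality is clear. If the other assertion fails, there are $R_k\to\infty$ and foliations $\mathcal F_k$ with $R_k$-windows $(\varphi_k,v_k)$ such that $v_k\to v$ locally uniformly, and each $U_k=U_{\varphi_k(\Delta)}(\mathcal F_k)$ has a uniformization $f_k$. We identify $B_{R_k}$ with its image and construct a uniformization of $U=U_\Delta(v)$.

**Step 1: a limit map.** The starting point $t\in\Delta$ and the time $z=\int dz$ are local coordinates everywhere on $U$. A leafwise path of $v$ is obtained by continuing the solution with initial value $t$ along a path in the time plane. For large $k$, the solution of $v_k$ with the same initial value continues along the same time path. Call the result the *$k$-th copy* of the original path. The copies converge to the original, uniformly in compact families of paths.

Cover $U$ by countably many small coordinate bidiscs. Each is obtained from a fixed time path by varying $t$ slightly and appending a short segment. For large $k$, copying defines a holomorphic map $\iota_k$ from such a bidisc to $U_k$, which preserves $t$ and is injective. A homotopy is a compact family of paths, so the maps $\iota_k$ from two bidiscs agree near any given common point for large $k$.

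Compose $f_k$ with a Möbius transformation depending holomorphically on $t$, so that $f_k\circ\iota_k=z+O(z^3)$ at the base points. By (1), the holomorphic functions $S_k=\{f_k\circ\iota_k,z\}$ are locally uniformly bounded. A diagonal subsequence converges locally uniformly to a holomorphic function $S$ on $U$.

Along each path, $f_k\circ\iota_k$ is the quotient of two solutions of $Y''+\frac12S_kY=0$ with fixed initial conditions. Hence $f_k\circ\iota_k$ converges locally uniformly to a holomorphic map $f:U\to\mathbb P^1$ that is locally injective on each fibre.

It remains to prove injectivity. Suppose that $f(a)=f(b)$ for distinct points $a,b$ of a fibre $\widetilde L$. Let $\widetilde L_k$ be the corresponding fibre of $U_k$.

**Step 2: $z(a)=z(b)$, and $\iota_k(a)=\iota_k(b)$ for large $k$.** By Hurwitz's theorem there are $b_k\to b$ in $\widetilde L$ with $f_k(\iota_k b_k)=f_k(\iota_k a)$. Thus $\iota_k(b_k)=\iota_k(a)$.

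Join $a$ to $b$ by a fixed polygonal path, and $b$ to $b_k$ by a short segment. The copy of this path is a loop in $\widetilde L_k$ of bounded time length, and its image is a finite graph. By (W), each simple cycle of this graph bounds a Jordan domain lying over the window. The time form of $v_k$ is holomorphic on such a domain, so its integral over the loop vanishes. This says that $z(b_k)=z(a)$. Therefore $z(b)=z(a)$, and $b_k=b$ for large $k$.

**Step 3: a contradiction.** Choose a square grid in $\mathbb C$ with a vertex at $z(a)$. If the grid is fine enough, $a$ and $b$ are joined in $\widetilde L$ by a simple path made of lifted grid edges. Call its vertices $a=a_0,\dots,a_m=b$.

After passing to a subsequence, the set of pairs $i<j$ with $\iota_k(a_i)=\iota_k(a_j)$ is independent of $k$. It contains $(0,m)$. Take such a pair with $j-i$ minimal, and let $\gamma$ be the subpath from $a_i$ to $a_j$. It does not backtrack, so its copy is a Jordan curve in $\widetilde L_k$. Let $J_k$ be a Jordan domain bounded by this curve.

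By (W) and the maximum principle, the projections $e_k:J_k\to\mathbb C^2$ take values in a fixed ball. The time function $z:J_k\to\mathbb C$ is a local biholomorphism. We normalize it so that it sends $\partial J_k$ to the fixed grid loop $z\circ\gamma$. Over each open grid square it is a proper local homeomorphism, hence a trivial finite covering. So $J_k$ is tiled by lifted squares.

By Stokes' formula, the total area of these squares is $|\int_{z\circ\gamma}\operatorname{Re}z\;d\operatorname{Im}z|$. Their number is therefore independent of $k$. A fixed number of squares can be glued in only finitely many ways. After passing to a further subsequence, we may identify all the $J_k$ with one tiled disc $J$, with the same function $z$ and the same boundary parametrization.

The maps $e_k:J\to\mathbb C^2$ are uniformly bounded and satisfy $de_k=v_k(e_k)\,dz$. They are thus uniformly Lipschitz, and a subsequence converges to a map $e$ with $de=v(e)\,dz$. On $\partial J$, the map $e$ is the projection of $\gamma$. By uniqueness for ordinary differential equations, $e$ avoids the zeros of $v$ and maps $J$ into one leaf.

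Hence the projection of $\gamma$ is a contractible loop in that leaf. This gives $a_i=a_j$, a contradiction. ∎

**Proof of Theorem A(2).** Let $v$ be the Hamiltonian field of $P$ divided by the greatest common divisor of its components. Fix $r$ as in Theorem A(1), and $R$ as in Lemma 2 for $(v,\Delta_r)$.

Let $X\subset\mathbb C^N$ be smooth and affine, with $0\in X$. Choose a linear map $\pi:\mathbb C^N\to\mathbb C^2$ and $\delta>0$ such that $\pi$ embeds $X\cap\{|Z|<\delta\}$. For small $\varepsilon>0$, the local inverse gives an embedding $\varphi(u)=\pi^{-1}(\varepsilon u)$ of $B_R$, with image
$$X\cap\{|Z|<\delta,\ |\pi(Z)|<\varepsilon R\}.$$
By Lemma 1(1), $(\varphi,v)$ is an $R$-window for the foliation by level curves of $Q=r^{-1}P(\pi/\varepsilon)$. Lemma 2 proves the assertion, with $i(t)=\varphi(1,rt)$.

If $X$ is projective, apply this to the complement of a hyperplane section $Y$. Choose $\pi$ so that neither of its components, regarded as a homogeneous linear form, vanishes identically on a component of $Y$. The leading form of $P$ is a nonzero multiple of $x^{402}y^3$, so $Q$ has a pole along every component of $Y$. Thus $Y$ is invariant, and adding it does not change the cylinder. ∎

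## 4. The quadratic example

For $v_0$, the coordinate $w=1/y$ gives
$$\frac{dx}{dw}=-\frac{x^2-1}{1+w^2(x^2-1)/4}. \tag{3}$$
Let
$$x=\chi(t,w)=t-(t^2-1)w+O(w^2)$$
be the solution with $\chi(t,0)=t$. For small $w\neq0$, the points $(\chi(t,w),1/w)$ form a punctured disc in a leaf $L_t\subset\mathbb C^2$. We need three facts about this puncture.

**(i)** *For $t=\pm1$, the coordinate $w$ identifies $L_t$ with $\mathbb C^*$.* Indeed, $v_0=y^2\partial_y$ on the lines $x=\pm1$.

**(ii)** *A small loop around the puncture has infinite order in $\pi_1(L_t)$.*

This group is free, so otherwise the loop is contractible. Being simple, it then bounds a compact disc, on the side opposite to the puncture. Filling in the puncture gives a compact Riemann surface on which $x$ is holomorphic, hence constant. Then $t=\pm1$ by (3), contradicting (i).

Consequently, if a coordinate $\omega$ identifies a neighbourhood of the puncture in $L_t$ with $\{0<|\omega|<M\}$, then the half-plane $\operatorname{Re}\log\omega<\log M$ embeds in $\widetilde L_t$.

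**(iii)** *There is $t_0\ge2$ such that, for $|t|\ge t_0$, the function*
$$\omega=\frac1{y/x-1/2}=tw\big(1+b(t)w+O(w^2)\big),\qquad b(t)=\frac1t-\frac t2, \tag{4}$$
*identifies a neighbourhood of the puncture with $\{0<|\omega|<100\}$.*

To see this, put $\kappa=1/x$. The equation of the leaves becomes
$$\frac{d\kappa}{d\omega}=\frac{\kappa(1-\kappa^2)}{1+\kappa^2(\omega+\omega^2/4)} .$$
It has the solution $\kappa\equiv0$. So for large $|t|$, the solution with $\kappa(0)=1/t$ is holomorphic, small and nowhere zero on $|\omega|<100$. The map
$$\omega\mapsto\Big(\frac1\kappa,\ \frac1\kappa\Big(\frac12+\frac1\omega\Big)\Big)$$
parametrizes the required punctured disc.

Put $r_0=t_0+2$ and $\Delta^\rho=\{|x|<r_0,\ y=1/\rho\}$. For small $\rho>0$ this is a cross-section, relatively compact in a larger one. The next proposition is Theorem B(1).

**Proposition 3.** *For all small $\rho>0$, the cylinder $U_{\Delta^\rho}(v_0)$ is not uniformizable.*

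*Proof.* Take $\rho$ so small that, for $|t|<t_0+1$ and $|w|<2\rho$, the function $\chi$ is holomorphic, $|\chi-t|<1$, and the denominator in (3) does not vanish. Put $\zeta=\log w$. Following leaves from the points $(\chi(t,\rho),1/\rho)$ defines a holomorphic map
$$\{|t|<t_0+1,\ \operatorname{Re}\zeta<\log2\rho\}\longrightarrow U_{\Delta^\rho}.$$
By (ii), it is injective on each half-plane $t=\mathrm{const}$.

Suppose $f$ is a uniformization, and let $S(t,\zeta)=\{f,\zeta\}$. By (1),
$$|S(t,\zeta)|\le 6\,(\log2\rho-\operatorname{Re}\zeta)^{-2}.$$
The averages $\frac1m\sum_{j=0}^{m-1}S(t,\zeta+2\pi ij)$ satisfy the same bound. A subsequence converges to a holomorphic function $\bar S$ that is $2\pi i$-periodic in $\zeta$ and tends to $0$ as $\operatorname{Re}\zeta\to-\infty$. Hence
$$\bar S=A(t)\,w+O(w^2),$$
with $A$ holomorphic for $|t|<t_0+1$.

For $t=\pm1$, fact (i) shows that $f$ is an injective function of $\zeta\in\mathbb C$. Thus $S(\pm1,\cdot)=0$, and
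$$A(1)=A(-1)=0. \tag{5}$$

Now fix $t$ with $|t|=t_0$, and put $\theta=\log\omega$. By (ii), (iii) and (1),
$$|\{f,\theta\}|\le6\,(\log100-\operatorname{Re}\theta)^{-2}.$$
Along a further subsequence, the corresponding averages of $\{f,\theta\}$ converge to a function $A_1\omega+O(\omega^2)$ on $|\omega|<100$. Cauchy's estimate on $|\omega|=100/e$ gives $|A_1|\le6e/100<1/6$.

By (4), near the puncture,
$$\theta=\zeta+\log t+b(t)w+O(w^2).$$
So translation by $2\pi i$ in $\zeta$ is also translation by $2\pi i$ in $\theta$. Moreover, $d\theta/d\zeta=1+O(w)$ and $\{\theta,\zeta\}=b(t)w+O(w^2)$ are periodic. Averaging the chain rule gives $A(t)=tA_1+b(t)$. Therefore
$$\Big|A(t)+\frac t2\Big|\le\frac{|t|}6+\frac1{|t|}<\frac{|t|}2\qquad(|t|=t_0).$$
By Rouché's theorem, $A$ has exactly one zero in $|t|<t_0$. This contradicts (5). ∎

### Concentrating the obstruction at a point

Let $N(\mathcal F)$ be the set of regular points that lie on no cross-section with a uniformizable cylinder.

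A uniformization restricts to every smaller cross-section. Also, suppose an injective holonomy map $h$ is realized on $\Delta$ by a continuous family of leafwise paths. Concatenation with these paths gives an isomorphism $U_\Delta\cong U_{h(\Delta)}$ covering $h$. It follows that
$$N(\mathcal F)\text{ is a union of leaves and is closed in the regular set.} \tag{6}$$
The foliation is nowhere uniformizable exactly when $N(\mathcal F)$ is the whole regular set.

**Proposition 4.** *There are a quadratic field $v_*=v_0+i\delta\,xy\,\partial_x$, with $\delta>0$, and a number $R\ge1$ with the following property. Let $\mathcal F$ be a foliation of $\mathbb P^2$ of any degree $n\ge2$. Suppose that in some affine chart it is given by a field $v$ of the form (2) with*
$$\|v-v_*\|_R<1/R .$$
*Then $N(\mathcal F)$ contains a point $q(v)\in B_R$. This point depends continuously on $v$, and it is a fixed point of a holonomy map with multiplier of modulus in $(0,1)$.*

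*Proof.* Consider the field $v_0+\varepsilon xy\,\partial_x$. Follow its leaves over the circle $y=e^{is}/\rho$, $0\le s\le2\pi$. This gives
$$\frac{dx}{ds}=i\,\frac{\varepsilon x+w(x^2-1)}{1+w^2(x^2-1)/4},\qquad w=\rho e^{-is}.$$
The return map $h(x;\varepsilon,\rho)$ is holomorphic for $|x|<r_0+1$ and small complex $\varepsilon,\rho$.

For $\rho=0$ it equals $e^{2\pi i\varepsilon}x$. For $\varepsilon=0$ it equals $x$, because the relevant solutions of (3) are holomorphic in a disc containing the circle $|w|=|\rho|$. Hence
$$|h(x;\varepsilon,\rho)-e^{2\pi i\varepsilon}x|\le C|\varepsilon||\rho|\qquad(|x|\le r_0).$$

Fix a small $\rho>0$ as in Proposition 3 with $C\rho<r_0$, and write $\Delta=\Delta^\rho$. For $\varepsilon=i\delta$ with $\delta>0$ small,
$$|h(x;\varepsilon,\rho)|\le(1-\delta)r_0+C\delta\rho<r_0\qquad(|x|\le r_0).$$
By Proposition 3 and Lemmas 1(1) and 2, $U_\Delta(v_*)$ is not uniformizable if $\delta$ is small enough. Fix such a $\delta$.

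Now apply Lemmas 1(2) and 2 to $v_*$. If $R$ is large and $\mathcal F$ is as in the statement, then $U_\Delta(\mathcal F)$ is not uniformizable. Also, for large $R$, the holonomy $h_v$ of $\mathcal F$ over the same circle is defined and injective on $\overline\Delta$, and maps it into $\Delta$.

By the Schwarz–Pick lemma, $h_v$ has a unique fixed point $q(v)$, which is attracting and depends continuously on $v$. The discs $h_v^m(\Delta)$ shrink to $q(v)$. Their cylinders are all isomorphic to $U_\Delta(\mathcal F)$, so none is uniformizable. Thus $q(v)\in N(\mathcal F)$. ∎

From now on, $v_*$ and $R$ are fixed.

## 5. Open sets of nowhere uniformizable foliations

We prove Theorem B(2). Fix $n\ge2$. Choose a polynomial field $v$ of degree $n$ that satisfies the conclusions of the density theorem and has $\|v-v_*\|_R<1/R$. Let $\mathcal F_0$ be its foliation of $\mathbb P^2$.

We show that every degree $n$ foliation $\mathcal F$ close to $\mathcal F_0$ is nowhere uniformizable. This also proves the affine statement. Indeed, $L_\infty$ is invariant for polynomial fields of degree $n$ close to $v$, so their cylinders over affine cross-sections are the same in $\mathbb C^2$ and in $\mathbb P^2$.

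**Step 1: linear holonomy.** By Koenigs' linearization theorem, there is a small cross-section $\Sigma=\{|\sigma|<2\}$, meeting $L_\infty$ only at $\sigma=0$, on which some holonomy map of $\mathcal F_0$ is $\sigma\mapsto\nu\sigma$, with $0<|\nu|<1$. We take $\Sigma$ relatively compact in a larger cross-section.

If $\psi$ is a holonomy germ at $0$ with multiplier $\mu$, then $\nu^{-m}\psi(\nu^m\sigma)\to\mu\sigma$ locally uniformly. The multipliers are dense in $\mathbb C^*$. So for every $\mu\in\mathbb C^*$, multiplication by $\mu$ is a uniform limit of holonomy maps on each closed disc in $\Sigma\cap\mu^{-1}\Sigma$.

**Step 2: a covering by contractions.** The leaf of $q(v)$ is dense, so it meets $\Sigma$ at a point $\sigma_0$ with $0<|\sigma_0|<1$. By Proposition 4, $\sigma_0$ is an attracting fixed point of a holonomy germ $\psi_0$. Replace $\psi_0$ by an iterate, and choose $r>0$ small. Then the discs
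$$D=\{|\sigma-\sigma_0|\le r\},\qquad D'=\{|\sigma-\sigma_0|\le4r\}$$
lie in $\{0<|\sigma|<1\}$, and $\psi_0$ is injective with $|\psi_0'|<1/8$ near $D'$.

For $\sigma_1\in D$, consider the map $(\sigma_1/\sigma_0)\psi_0$. Its derivative has modulus less than $1/4$ on $D'$. It sends $D'$ into $\operatorname{int}D'$, and it sends $\operatorname{int}D$ onto a neighbourhood of $\sigma_1$. By Step 1 and compactness, there are finitely many holonomy maps $\psi_1,\dots,\psi_l$, defined near $D'$, with
$$\psi_j(D')\subset\operatorname{int}D',\qquad \max_{D'}|\psi_j'|<\tfrac12,\qquad D\subset\bigcup_{j=1}^l\psi_j(\operatorname{int}D). \tag{7}$$

These maps persist for $\mathcal F$ near $\mathcal F_0$, and still satisfy (7). Put $Z=N(\mathcal F)\cap\Sigma$. By (6), $Z$ is closed in $\Sigma$ and invariant under holonomy. By continuity of $q$, it contains a point $\sigma_*\in D$.

By (7), for each $m$, every point of $D$ belongs to some set $\psi_{j_1}\circ\dots\circ\psi_{j_m}(D)$. This set has diameter at most $2^{1-m}r$, and it contains a point of $Z$, namely the image of $\sigma_*$. Hence $D\subset Z$.

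**Step 3: the unit disc of $\Sigma$.** Every $\mathcal F_0$-leaf through the compact annulus $\mathcal A=\{|\nu|/2\le|\sigma|\le1\}$ is dense, so it meets $\operatorname{int}D$. By compactness, every $\mathcal F$-leaf through $\mathcal A$ also meets $\operatorname{int}D$ when $\mathcal F$ is close to $\mathcal F_0$. Thus $\mathcal A\subset Z$.

Let $D_1=\{|\sigma|\le1\}$, and let $\lambda$ be the holonomy map of $\mathcal F$ that continues $\sigma\mapsto\nu\sigma$. It is a contraction of $D_1$ into itself, and $D_1=\mathcal A\cup\lambda(D_1)$. So the sets $\lambda^m(\mathcal A)$, $m\geq0$, cover $D_1$ except possibly for the fixed point of $\lambda$. Since $Z$ is closed, $D_1\subset Z$.

**Step 4: all leaves.** Remove from $\mathbb P^2$ small open balls, with disjoint closures, around the singular points of $\mathcal F_0$. Call the remaining compact set $K$. Every $\mathcal F_0$-leaf, including the one at infinity, meets $\operatorname{int}D_1$. By compactness, for $\mathcal F$ close to $\mathcal F_0$, every point of $K$ is regular and its leaf meets $\operatorname{int}D_1$. Thus $K\subset N(\mathcal F)$.

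Finally, every leaf of $\mathcal F$ meets $K$. Otherwise it would lie in one of the small balls, and so would be a bounded orbit of a polynomial field in an affine chart. Local solutions would then exist for a uniform time radius at all its points. They would continue to a bounded nonconstant entire solution, contradicting Liouville's theorem.

By (6), $N(\mathcal F)$ is the whole regular set. ∎

## 6. Random foliations

We prove both parts of Theorem C together. Put $V=(0,Q_1,Q_2)$ in the first case and $V=(Q_0,Q_1,Q_2)$ in the second. In both cases, $V$ almost surely defines a degree $n$ foliation $\mathcal F_V$ of $\mathbb P^2$.

Let $O\subset\mathbb C^2$ be a fixed small ball about $[1:0:0]$. It suffices to prove that
$$N(\mathcal F_V)\cap O\neq\emptyset\quad\text{outside an event of probability at most }e^{-cn^2}. \tag{8}$$
In the first case, all affine leaves are almost surely dense, so (6) and (8) give part 1. In the second case, unitary invariance gives part 2. Below, positive constants are independent of $n$, and $n$ is large.

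The Kostlan distribution is the standard complex Gaussian for the unitarily invariant norm
$$\|Q\|^2=\frac{(n+1)(n+2)}2\int_{\mathbb P^2}\frac{|Q(Z)|^2}{|Z|^{2n}}\,d\mu, \tag{9}$$
where $\mu$ is the Fubini–Study probability measure. Let $\|V\|^2$ be the sum of the squared norms of the components of $V$.

Let $\mathcal K$ be the compact set of unitary $3\times 3$ matrices $M$ with $|M_{00}|\ge1/2$. For $M\in\mathcal K$, use the affine chart $\varphi_M(u)=[M(1,u/\sqrt n)]$. Put
$$G_M(u)=V\big(M(1,u/\sqrt n)\big),\qquad \Pi_s(W_0,W')=W'-W_0\,s\quad(s,W'\in\mathbb C^2).$$
In this chart, $\mathcal F_V$ is given by the field
$$v_M(u)=\Pi_{u/\sqrt n}\,M^{-1}G_M(u),$$
which has the form (2) and depends linearly on $V$.

**Step 1: one chart.** We claim that there is $p>0$ such that
$$\Pr\big(\|v_M-v_*\|_R<1/(2R)\big)\ge p\qquad\text{for all }M\in\mathcal K. \tag{10}$$

The kernel of $\Pi_0M^{-1}$ is spanned by the first column of $M$. Since $M_{00}\ne0$, this map restricts to an isomorphism from $\{W_0=0\}$ to $\mathbb C^2$. So there is a quadratic map $Y_M:\mathbb C^2\to\{W_0=0\}$, continuous in $M$, with $\Pi_0M^{-1}Y_M=v_*$. For large $n$, the inequality $\|G_M-Y_M\|_R<1/(8R)$ implies the event in (10).

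By unitary invariance, the random components of $G_M$ are independent and distributed as
$$\sum_{|\beta|\le n}c_{n,\beta}\,\xi_\beta u^\beta,\qquad 
c_{n,\beta}^2=\frac{n!}{\beta!\,(n-|\beta|)!\,n^{|\beta|}}\le\frac1{\beta!}.$$
For fixed $\beta$, we have $c_{n,\beta}^2\to1/\beta!$.

The series $\sum_\beta R^{|\beta|}/\sqrt{\beta!}$ converges. By Markov's inequality there is $d\ge2$, independent of $n$, such that the terms of $G_M$ of degree greater than $d$ have total norm less than $1/(16R)$ with probability at least $1/2$.

The terms of degree at most $d$ are independent of these. They form a Gaussian vector of fixed dimension, with variances bounded above and away from zero. So their sum is within $1/(16R)$ of $Y_M$ with probability bounded below, uniformly in $M$ and large $n$. This proves (10).

**Step 2: many charts.** The sets $\varphi_M(B_{2R})$ are Fubini–Study balls of radius $O(n^{-1/2})$. Choose $M_1,\dots,M_m\in\mathcal K$, with $m\ge c_1n^2$, for which these balls are disjoint and lie in $O$.

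In the chart $\varphi_M$, the measure integrated in (9), including its prefactor, is
$$\frac{(n+1)(n+2)}{\pi^2n^2}\,\big|Q(M(1,u/\sqrt n))\big|^2\,\big(1+|u|^2/n\big)^{-n-3}\,d\mathrm{vol}(u).$$
The weight is bounded below on $B_{2R}$, uniformly in $n$. The submean inequality therefore gives, for every $V$,
$$\sum_{j=1}^m\|v_{M_j}\|_R^2\le C\|V\|^2. \tag{11}$$

**Step 3: concentration.** Let $\mathcal G$ be the set of $V$ for which $\|v_{M_j}-v_*\|_R<1/(2R)$ for at least $pm/2$ indices $j$. By (10), the expected number of such indices is at least $pm$. Hence $\Pr(\mathcal G)\ge p/2$.

Let $\mathcal B$ be the set of $V$ for which $\|v_{M_j}-v_*\|_R\ge1/R$ for every $j$. Applying (11) to the difference of an element of $\mathcal G$ and an element of $\mathcal B$ gives
$$\operatorname{dist}(\mathcal G,\mathcal B)^2\ge\frac{pm}{8CR^2}\ge c_2n^2 .$$

The Gaussian concentration inequality [Ma] states that, for any two Borel sets and in any dimension,
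$$\Pr(\mathcal G)\Pr(\mathcal B)\le\exp\big(-\operatorname{dist}(\mathcal G,\mathcal B)^2/4\big).$$
Thus $\Pr(\mathcal B)\le(2/p)\,e^{-c_2n^2/4}\le e^{-cn^2}$ for some $c>0$ and all large $n$.

For almost every $V\notin\mathcal B$, Proposition 4 applies in one of the charts $\varphi_{M_j}$ and gives a point of $N(\mathcal F_V)$ in $O$. This proves (8) and Theorem C. ∎
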